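# Universality at the origin for non-Hermitian random matrices with symmetries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the eigenvalues closest to the origin of non-Hermitian random matrices with symmetries, such as complex antisymmetric, complex Hamiltonian and chiral matrices. Numerical work indicates that their statistics depend only on the symmetry class. We prove this for 28 of the 38 classes, including all ten that are complex vector spaces. The entries are independent up to symmetry and may be discrete, and only two of their moments are prescribed. The limit is the zero set of a random entire function, built from the hard edge of a Laguerre ensemble and a Gaussian matrix. We also prove universality at zero energy for Hermitian Wigner matrices in all seven nonstandard Altland–Zirnbauer classes.

## 1 Introduction

The local eigenvalue statistics of a large non-Hermitian matrix with independent entries agree with those of the Ginibre ensemble. Tao and Vu [TV15] proved this when four moments of the entries are Gaussian. Two moments are now known to suffice, both at the edge [CES] and in the bulk [MO, Osm].

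Symmetries change the picture. Non-Hermitian matrices fall into 38 symmetry classes [BL, KSUS]. Simulations show only three kinds of statistics in the bulk [HKKU], but many more at the origin, which is fixed by the spectral symmetry $z\mapsto -z$. Xiao, Shindou and Kawabata [XSK] studied these *hard-edge statistics* and found numerically that they depend only on the class; see [KR] for a review. They are known exactly for some Gaussian chiral ensembles arising in QCD [Osb]. We are not aware of a proof of their universality in any class with the symmetry $z\mapsto-z$. The nearest result [KOV] treats products of independent matrices, which cover the simplest chiral class, but it assumes four matching moments and stays away from the origin.

More is known about small singular values. Their universality for i.i.d. entries was proved in [TV10]. Che and Lopatto [CL] gave a dynamical proof, which also covers sparse matrices. They add a small Gaussian component, show that the smallest singular values relax in a short time, and remove the component by Green function comparison. The relaxation rests on a reflection symmetry: the singular values move in a Weyl chamber of the hyperoctahedral group.

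This paper applies that idea to complex eigenvalues. We prove that the characteristic polynomial, rescaled at the origin, converges to a random entire function that depends only on the class. The result holds in the 28 classes whose singular values have the reflection symmetry. In 21 of them the spectrum is invariant under $z\mapsto -z$. The other ten classes are built from Hermitian blocks, and we do not treat them.

The reflection symmetry is used twice. It gives a short entropy proof of relaxation, which works for seven types of matrices at once. It also provides the cancellation that makes the limiting determinant converge. The main additional ingredient is a comparison theorem, which allows us to replace the singular vectors by Haar distributed ones. No formula for the joint law of the complex eigenvalues is needed.

Several ideas come from elsewhere. The closest precedent for our limit is due to Vianna [V]. For two *independent* complex i.i.d. matrices $A$ and $B$, he expressed the local limit of $\det(A-zB)$ through the hard edge of $A$, using an expansion in principal minors. Section 7 adapts that expansion. In our problem $B$ is deterministic, which is the reason for Section 6. Averaging an entropy bound in time goes back to [ESY], conditioning on distant particles to [BEY], and the short time comparison to [BY]. The gain from an unmatched index in Lemma 6.5 is familiar from [SX].

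## 2 Overview and main result

Here we define the model, state the results, and derive the main theorem from statements proved later. The first part of the argument concerns singular values and has the three steps of [CL]: a local law (Section 4), short time universality (Section 3), and removal of the time evolution (Section 5). The second part passes to eigenvalues. Section 6 randomizes the singular vectors, and Section 7 computes the limit.

Throughout, $N$ is even. An event holds with *overwhelming probability* if, for every $D$, it fails with probability at most $N^{-D}$ for large $N$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_q$ for Schatten norms. Quaternion matrices are identified with complex matrices of twice the size. We set

$$\widehat A=\begin{pmatrix}0&A\\A^*&0\end{pmatrix},\qquad \omega_0=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$

Our ensembles are built from seven types of $N\times N$ matrices $Y$.

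| Class of $\widehat Y$ | $Y$ | Group | Action | $e$ | $r$ | $(\beta,\alpha)$ |
|---|---|---|---|---|---|---|
| BDI | real | $O(N)^2$ | $UYV^*$ | $1$ | $N$ | $(1,0)$ |
| AIII | complex | $U(N)^2$ | $UYV^*$ | $1$ | $N$ | $(2,1)$ |
| CII | quaternion | $Sp(N)^2$ | $UYV^*$ | $1$ | $N$ | $(4,3)$ |
| D | real, $Y^T=-Y$ | $O(N)$ | $UYU^T$ | $\omega_0$ | $N/2$ | $(2,0)$ |
| C | quaternion, $Y^*=-Y$ | $Sp(N)$ | $UYU^*$ | $\mathbf i$ | $N$ | $(2,2)$ |
| CI | complex, $Y^T=Y$ | $U(N)$ | $UYU^T$ | $1$ | $N$ | $(1,1)$ |
| DIII | complex, $Y^T=-Y$ | $U(N)$ | $UYU^T$ | $\omega_0$ | $N/2$ | $(4,1)$ |

The following facts are classical [AZ, F]. The group brings $Y$ to the form $D(d)=\bigoplus_{i\le r}d_ie$, where $0\le d_1\le\dots\le d_r$ are the singular values. In these coordinates, Lebesgue measure is Haar measure times

$$\mathcal J(d)\,\mathrm dd=\prod_{i<j}(d_j^2-d_i^2)^\beta\prod_id_i^\alpha\,\mathrm dd.$$

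Moreover,

$$\text{each reflection } d_i\mapsto-d_i \text{ is realized by a group element acting only on the $i$-th diagonal block.}\tag{2.1}$$

Indeed, take $U=-1$, $V=1$ in the first three types, $U=\mathbf j$ in type C, $U=i$ in type CI, and a transposition in types D and DIII.

**Definition 2.1.** A *Wigner block* is a matrix $Y=N^{-1/2}(y_{ab})$ of one of these types, over $\mathbb F\in\{\mathbb R,\mathbb C,\mathbb H\}$. Its entries are centered and independent up to the symmetry, and $\mathbb E|y_{ab}|^q\le C_q$ for all $q$. For $a\ne b$, the real vector $y_{ab}\in\mathbb F$ has covariance $I/\dim\mathbb F$.

The *Gaussian block* has density proportional to $e^{-\theta|Y|^2/2}$, where $\theta=\beta r$ and $|Y|^2=\sum d_i^2$. It is a Wigner block. By Lemma 3.3, its rescaled singular values $Nd_i$ converge in law to a sequence $0<x_1\le x_2\le\cdots$ with $\sum x_i^{-2}<\infty$.

Now take a fixed number of independent Wigner blocks $Y^{(c)}$. Let $M$ be a block diagonal matrix with a fixed number of diagonal blocks, each of which is some $Y^{(c)}$ or its transpose, conjugate or adjoint. The indices of $M$ that come from the index $a$ of the blocks form the *site* $a$. We order indices by site, so that $M$ acts on $\mathbb C^m\otimes\mathbb C^{N/2}$, with $\mathbb C^m$ spanning two consecutive sites.

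The product $\mathcal K$ of the groups of the $Y^{(c)}$ acts by $\gamma\cdot M=U_\gamma MV_\gamma^*$. The matrices $U_\gamma$ and $V_\gamma$ are direct sums of factors of $\gamma$ and their complex conjugates.

**Definition 2.2.** Let $j_1,j_2$ be fixed unitary $m\times m$ matrices, and put $J_l=j_l\otimes I_{N/2}$ and $J=J_1^{-1}J_2^{-1}$. We call $X=J_1MJ_2$ a *balanced ensemble* if

$$\int_{\mathcal K}U_\gamma^*JV_\gamma\,\mathrm d\gamma=0.\tag{2.2}$$

**Remark.** Appendix A lists the 28 classes and verifies (2.2) for each. Examples are a complex antisymmetric block $Y$, the Hamiltonian matrix $(\omega_0\otimes I)Y$ with $Y$ complex symmetric, and $\left(\begin{smallmatrix}0&Y\\Y'&0\end{smallmatrix}\right)$ with $Y,Y'$ independent. Condition (2.2) excludes Hermitian matrices, whose eigenvalues live on a different scale.

We next describe the limit. The normal form of $M$ is $\sum_pd_pe_p$. Here $p=(c,i)$ labels the $i$-th singular value of $Y^{(c)}$, and $e_p$ is the partial isometry formed by the corresponding copies of $e$. Let $(x_p)$ consist of independent limiting sequences, one for each $c$. By Lemma 6.2, for Haar distributed $\gamma$ the finite corners of $\sqrt N\,U_\gamma^*JV_\gamma$ converge in law to those of an infinite centered Gaussian matrix $g$. Take $g$ independent of $x$, and put

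$$f^{[k]}(\zeta)=\det\Big(I-\zeta\sum_{p=(c,i),\ i\le k}x_p^{-1}e_p^*\,g\Big).$$

This is a finite determinant. Its law does not depend on the entry distributions.

**Theorem 2.3.** *Let $X$ be a balanced ensemble. The polynomials $f^{[k]}$ converge locally uniformly, in probability, to a random entire function $f$ with $f(0)=1$. The matrix $X$ is invertible with probability tending to one, and*

$$f_N(\zeta)=\frac{\det(X-\zeta/\sqrt N)}{\det X}$$

*converges in law to $f$ for the topology of locally uniform convergence. In particular, the point process $\sum_{\lambda\in\operatorname{spec}X}\delta_{\sqrt N\lambda}$ converges in law to the zero process of $f$.*

Thus the local statistics at the origin, including the law of the eigenvalue of least modulus, are those of the Gaussian ensemble in the same class. The proof uses the following result on singular values.

**Theorem 2.4.** *For every Wigner block, the sequence $((Nd_i)^{-1})_{i\le r}$, extended by zeros, converges in law in $\ell^2$ to $(x_i^{-1})_{i\ge1}$.*

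The eigenvalues of $\widehat Y$ are $\pm d_i$, so this is universality at zero energy in the seven nonstandard Hermitian classes. For BDI and AIII, convergence of the smallest singular values is known [TV10, CL]. Class D includes the skew adjacency matrix of a random tournament.

### 2.1 Proof of Theorem 2.3

Fix a small $\varepsilon>0$ and set $\eta_0=N^{-1-\varepsilon}$ and $H=\widehat M$. For a matrix $W$ of the same size as $M$, define

$$L_\eta(\zeta)=\log\big|\det\big(H-N^{-1/2}\widehat{\zeta W}-i\eta\big)\big|,\qquad F_\eta(\zeta)=e^{L_\eta(\zeta)-L_\eta(0)}.$$

Then $L_\eta(\zeta)=\sum_j\log(s_j^2+\eta^2)$, where the $s_j$ are the singular values of $M-\zeta W/\sqrt N$. Take $W=J$, so that $F_0=|f_N|^2$. By Theorem 2.4, $X$ is invertible with probability tending to one, and

$$0\le L_{2\eta_0}(0)-L_0(0)\le C\eta_0^2\sum_pd_p^{-2}\to0\quad\text{in probability}.\tag{2.3}$$

Proposition 7.1 constructs $f$. Together with Proposition 6.1, it gives

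$$\log\int F_\eta\,\mathrm d\mu\ \longrightarrow\ \log\int|f|^2\,\mathrm d\mu\tag{2.4}$$

in law, jointly for $\eta\in\{\eta_0,2\eta_0\}$ and finitely many compactly supported probability measures $\mu$ for which the right side is almost surely finite.

First let $\mu$ be uniform on a circle centered at zero. By (2.3), $|f_N|^2\le(1+o(1))F_{\eta_0}$ everywhere. Hence the $f_N$ are tight as entire functions.

Next, by Fubini's theorem there is a countable dense set of points $\zeta$ with $\mathbb P(f(\zeta)=0)=0$. At such a point, (2.3) and (2.4) give $L_{2\eta_0}(\zeta)-L_{\eta_0}(\zeta)\to0$ in probability. If $u\ge0$ and $\frac{1+4u}{1+u}\le2$, then $\log(1+u)\le C\log\frac{1+4u}{1+u}$. Applying this to $u=\eta_0^2/s_j^2$ gives $L_{\eta_0}(\zeta)-L_0(\zeta)\to0$.

Therefore the values of $|f_N|$ on the dense set converge jointly in law to those of $|f|$. An entire function equal to $1$ at the origin is determined by these values, so every subsequential limit of $f_N$ has the law of $f$. Hurwitz's theorem gives the convergence of the zeros. ∎

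## 3 Short time universality

In this section $Y$ is a single Wigner block. Let $B_t$ be an independent matrix Brownian motion such that $B_1$ is the Gaussian block, and put $Y_t=Y+B_t$. Then $Y_t/\sqrt{1+t}$ is a Wigner block. In type BDI, the singular values of $Y_t$ follow the Dyson Brownian motion studied in [CL]. We set

$$T=N^{-2/3},\qquad K=\lfloor N^{1/20}\rfloor,\qquad K_1=\lfloor N^{1/4}\rfloor.$$

**Theorem 3.1.** *The conclusion of Theorem 2.4 holds for $Y_t$ when $t$ is uniform on $[T,2T]$ and independent of everything else.*

### 3.1 Preliminaries

For a weight $w\ge0$, let $\rho_w$ be the probability measure on $0<\lambda_1<\dots<\lambda_q$ with density proportional to $\prod_{i<j}(\lambda_j-\lambda_i)^\beta\prod_iw(\lambda_i)$.

**Lemma 3.2.** *If $w(a)\tilde w(b)\le w(b)\tilde w(a)$ for all $a<b$, then $\rho_w$ stochastically dominates $\rho_{\tilde w}$.*

**Proof.** By the Holley–Preston inequality [P], it suffices that the densities satisfy $\rho_w(\lambda\vee\lambda')\rho_{\tilde w}(\lambda\wedge\lambda')\ge\rho_w(\lambda)\rho_{\tilde w}(\lambda')$. For the weights this is the hypothesis. For an interaction factor, the only nontrivial case is, up to symmetry, $\lambda_j\ge\lambda_j'$ and $\lambda_i\le\lambda_i'$. Then

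$$(\lambda_j-\lambda_i')(\lambda_j'-\lambda_i)-(\lambda_j-\lambda_i)(\lambda_j'-\lambda_i')=(\lambda_j-\lambda_j')(\lambda_i'-\lambda_i)\ge0.\qquad∎$$

**Lemma 3.3.** *For the Gaussian block and each fixed $k$, the vector $(Nd_1,\dots,Nd_k)$ converges in law to an almost surely positive limit $(x_1,\dots,x_k)$. Moreover, $\mathbb E\sum_{i>k}(Nd_i)^{-2}\le C/k$.*

**Proof.** The variables $\lambda_i=d_i^2$ have law $\rho_w$ with $w(\lambda)=\lambda^{(\alpha-1)/2}e^{-\theta\lambda/2}$. This is the $(\beta,a)$-Laguerre ensemble with $a=(\alpha+1)/\beta-1>-1$. The first claim is the hard edge limit of Ramírez and Rider [RR, Theorem 1], which holds for all $\beta>0$ and $a>-1$.

Given $\lambda_1,\dots,\lambda_k$, the remaining points have weight $w(\lambda)\prod_{i\le k}(\lambda-\lambda_i)_+^\beta$. By Lemma 3.2 they dominate the ensemble with weight $\lambda^he^{-\theta\lambda/2}$, where $h=(\alpha-1)/2+\beta k$. Applying $\sum_i\partial_i$ to the density of that ensemble and integrating gives $\mathbb E\sum\lambda_i^{-1}=(r-k)\theta/(2h)\le CN^2/k$. ∎

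### 3.2 Local equilibrium

Given $Y$, the singular values of $Y_t$ have density proportional to

$$\mathcal J(d)\,e^{-\theta|d|^2/(2t)}Z_t(d),\qquad Z_t(d)=\int\exp\Big(\frac\theta t\langle Y,\gamma\cdot D(d)\rangle\Big)\mathrm d\gamma,$$

where the inner product is that of the norm $|\cdot|$. The function $\log Z_t$ is convex on $\mathbb R^r$, and by (2.1) it is even in each coordinate. Hence

$$\partial_i\log Z_t(d)\ge0\qquad\text{when }d_i\ge0.\tag{3.1}$$

Let $\nu_t$ be the conditional law of $(d_1^2,\dots,d_K^2)$ given $Y$ and $(d_j)_{j>K}$. Deleting the factor $Z_t$ from its density gives the measure $\rho_{w_t}$, where

$$w_t(\lambda)=\lambda^{(\alpha-1)/2}e^{-\theta\lambda/(2t)}\prod_{j>K}(d_j^2-\lambda)_+^\beta.$$

**Lemma 3.4.** *We have $T^{-1}\int_T^{2T}\mathbb E\,\|\nu_t-\rho_{w_t}\|_{TV}\,\mathrm dt\to0$.*

**Proof.** Put $\mathcal Y=\log Z_t(d)-\log Z_t(0,\dots,0,d_{K+1},\dots,d_r)$. By (3.1) and convexity,

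$$0\le\mathcal Y\le\sum_{i\le K}d_i\,\partial_i\log Z_t(d).$$

Since $\nu_t$ is proportional to $e^{\mathcal Y}\rho_{w_t}$ and $\mathcal Y\ge0$, the relative entropy of $\nu_t$ with respect to $\rho_{w_t}$ is at most $\nu_t(\mathcal Y)$.

By Corollary 4.2, we can choose $\ell=CK/N$ so that $d_{K+1}\le\ell$ with overwhelming probability. Take a smooth even function $\phi$ supported in $[-2\ell,2\ell]$, with $\phi'(x)=x$ on $[0,\ell]$ and $0\le\phi'\le C\ell$ on $[0,\infty)$. On the event $d_{K+1}\le\ell$, (3.1) gives $\mathcal Y\le\sum_{i\le r}\phi'(d_i)\partial_i\log Z_t$.

Let $\Phi=\sum_i\phi(d_i)$. This is a smooth function of the matrix, with gradient $\gamma\cdot D(\phi'(d))$ at $\gamma\cdot D(d)$. Since $B_t$ has the law of $\sqrt tB_1$,

$$\frac{\mathrm d}{\mathrm dt}\mathbb E\Phi(Y_t)=\frac1{2t}\mathbb E\langle\nabla\Phi(Y_t),Y_t-Y\rangle=\frac1{2t}\mathbb E\sum_i\phi'(d_i)\Big(d_i-\frac t\theta\partial_i\log Z_t\Big).$$

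In the last step we used that, given $Y$ and $d$, the density of $\gamma$ is the normalized integrand of $Z_t$.

By Corollary 4.2, the expected number of $d_i\le2\ell$ is $O(K)$. Thus $\mathbb E|\Phi|$ and $\mathbb E\sum\phi'(d_i)d_i$ are both $O(K\ell^2)$. Integrating in time gives

$$\frac1T\int_T^{2T}\mathbb E\sum_i\phi'(d_i)\,\partial_i\log Z_t\,\mathrm dt\le\frac{C\theta K\ell^2}T\le\frac{CK^3}{NT}\to0.$$

Pinsker's inequality completes the proof. ∎

### 3.3 Conclusion

**Proof of Theorem 3.1.** Fix $\delta\in(0,1/2)$. Let $\tilde d_i$ be the singular values of an independent Gaussian block, and put $\lambda_j=d_j^2$ and $\lambda_j^\pm=(1\pm\delta)^2\tilde d_j^2$. Given $(\lambda^\pm_j)_{j>K}$, the first $K$ points $\lambda_i^\pm$ have law $\rho_{w^\pm}$. Here $w^\pm$ is obtained from $w_t$ by replacing $t$ with $(1\pm\delta)^2$ and $\lambda_j$ with $\lambda_j^\pm$.

By Corollary 4.2, with overwhelming probability

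$$(1+\delta)\lambda_j^-\le\lambda_j\le(1+\delta)^{-1}\lambda_j^+\qquad(K<j\le K_1).$$

Also, all three sequences are at least $cj^2/N^2$ for $j>K$, and at most $CK^2/N^2$ for $j=K+1$. For $0<\lambda<\lambda_{K+1}$,

$$\Big(\log\frac{w^+}{w_t}\Big)'(\lambda)\ge\beta\sum_{j>K}\Big(\frac1{\lambda_j-\lambda}-\frac1{\lambda_j^+-\lambda}\Big)-\frac{CN}T\ge\frac{c\delta N^2}{K^2}-\frac{CN^2}{K_1}-\frac{CN}T>0.$$

Here we kept the term $j=K+1$, dropped the nonnegative terms with $K+1<j\le K_1$, and bounded the rest in absolute value. The same estimate holds for $(\log(w_t/w^-))'$ on $(0,\lambda_{K+1}^-)$.

Lemma 3.2 now places $\rho_{w_t}$ between $\rho_{w^-}$ and $\rho_{w^+}$ in the stochastic order. By Lemma 3.4, uniformly over increasing functions $\psi:\mathbb R^K\to[0,1]$,

$$\mathbb E\psi\big((1-\delta)\tilde d\big)-o(1)\le\mathbb E\psi(d)\le\mathbb E\psi\big((1+\delta)\tilde d\big)+o(1).$$

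Apply this to indicators of upper orthants and let $\delta\to0$. With Lemma 3.3, this gives convergence of $(Nd_i)_{i\le k}$. Next apply it to the increasing event $\sum_{k<i\le K}(Nd_i)^{-2}\le s$. This shows that the sum tends to zero in probability as $N\to\infty$ and then $k\to\infty$. The terms with $i>K$ contribute $O(1/K)$. ∎

## 4 Local law

### 4.1 Weak law

Write $G(z)=(\widehat Y-z)^{-1}$, let $G_{aa}$ be its diagonal block at site $a$, and put

$$v(\eta)=\frac1r\sum_i\frac\eta{d_i^2+\eta^2},\qquad v_{sc}(\eta)=\frac{\sqrt{\eta^2+4}-\eta}2.$$

**Lemma 4.1.** *Fix $\nu\in(0,1)$. With overwhelming probability, $\|G_{aa}(i\eta)-iv_{sc}(\eta)\|\le N^{-\nu/4}$ for all $a$ and all $\eta\in[N^{-1+\nu},10]$.*

**Proof.** Let $h_{ab}$ be the site blocks of $\widehat Y$, and let $G^{(a)}$ be the resolvent with site $a$ removed. Schur's formula reads

$$G_{aa}^{-1}=h_{aa}-i\eta-\sum_{b,b'\ne a}h_{ab}G^{(a)}_{bb'}h_{b'a}.$$

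If $Y'$ is the minor of $Y$, then $G^{(a)}=\left(\begin{smallmatrix}iP&R\\R^*&iP'\end{smallmatrix}\right)$. Here $P=\eta(Y'Y'^*+\eta^2)^{-1}$, $P'=\eta(Y'^*Y'+\eta^2)^{-1}$ and $R=Y'(Y'^*Y'+\eta^2)^{-1}$. The diagonal entries of $P$ and $P'$ are real and have the same sum $Nv^{(a)}$.

The upper right entry of $h_{ab}G^{(a)}_{bb}h_{ba}$ is $Y_{ab}R_{bb}^*Y_{ba}$. Its conditional mean vanishes in every type. In the first three types $Y_{ab}$ and $Y_{ba}$ are independent. In types CI and DIII, $\mathbb Ey_{ab}^2=0$. In types D and C the mean is $-N^{-1}\operatorname{Re}R_{bb}$, and $R$ is anti-Hermitian. The lower left entry is its adjoint. So the sum in Schur's formula has conditional mean $iv^{(a)}I$.

Interlacing gives $|v-v^{(a)}|\le C/(N\eta)$. We use the large deviation bound for quadratic forms [BK, Theorem 3.6], whose proof by decoupling applies to independent vectors of bounded dimension. Together with the Ward identity, it bounds the fluctuation of the sum by

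$$N^{\nu/10}N^{-1}\|G^{(a)}\|_2\le CN^{\nu/10}\sqrt{v^{(a)}/(N\eta)}.$$

By a net argument this holds for all $a$ and $\eta$ with overwhelming probability.

On this event, whenever $v(\eta)\le3$ and $\eta+v(\eta)\ge1/10$,

$$G_{aa}=\frac i{\eta+v}+O(N^{-\nu/3}),\qquad\text{and hence}\qquad v=\frac1{\eta+v}+O(N^{-\nu/3}).$$

The map $v\mapsto v-(\eta+v)^{-1}$ has derivative at least $1$, so $v=v_{sc}+O(N^{-\nu/3})$. The two conditions hold for $\eta\ge1$. They propagate from $2\eta$ to $\eta$, because $v(2\eta)/2\le v(\eta)\le2v(2\eta)$. ∎

**Corollary 4.2.** *Fix $\nu,\delta>0$. With overwhelming probability, $\#\{i:d_i\le\eta\}\le CN\eta$ for all $\eta\ge N^{-1+\nu}$. Moreover, $d_j\ge cj/N$ for $j\ge K$, and $|2rd_j/(\pi j)-1|\le\delta$ for $K\le j\le K_1$.*

**Proof.** The counting function is at most $2r\eta v(\eta)$, which gives the first two claims. For the third, work on the event of Lemma 4.1 and take any sequence $E=E_N\in[N^{-0.99},N^{-0.5}]$. The measure $(rE)^{-1}\sum_i\delta_{d_i/E}$ integrates $u/(x^2+u^2)$ to $v(uE)$, which tends to $1$ for each $u>0$. By the continuity theorem for Stieltjes transforms, this measure converges vaguely to $(2/\pi)\,\mathrm dx$ on $[0,\infty)$. Thus $\#\{i:d_i\le E\}=(2/\pi+o(1))rE$, uniformly in $E$. ∎

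### 4.2 Green function derivatives

From now on $H=\widehat M$ and $G(z)=(H-z)^{-1}$. Lemma 4.1 applies to each summand of $H$. Let $\Pi_a$ be the projection onto site $a$. Put $\eta_1=N^{-1+\varepsilon}$ and

$$\Lambda=I+\sum_{j\ge0,\ 2^j\eta_1\le2}\operatorname{Im}G(i2^j\eta_1).$$

Define $\|A\|_\Lambda=\|\Lambda^{1/2}A\Lambda^{1/2}\|_1$ and $[B]=\|\Lambda^{-1/2}B\Lambda^{-1/2}\|$. Then

$$[B_1AB_2]\le[B_1]\,\|A\|_\Lambda\,[B_2],\qquad|\operatorname{tr}(B_1A_1\cdots B_qA_q)|\le\prod_j[B_j]\,\|A_j\|_\L.\tag{4.1}$$

**Lemma 4.3.** *The following hold for every $H$ and all Hermitian $A,A_1,\dots,A_q$.*

1. *$c(H^2+\eta_1^2)^{-1/2}\le\Lambda\le I+C(H^2+\eta_1^2)^{-1/2}$, and $[G(i\eta)]\le C\max(1,\eta_1/\eta)$.*
2. *$[\partial_{A_1}\cdots\partial_{A_q}\Lambda]\le C_q\log N\prod_j\|A_j\|_\Lambda$.*
3. *If $\|A\|_\Lambda\le N^{-1/4}$, then $\Lambda(H+A)\le2\Lambda(H)$.*

**Proof.** The first claim is checked on each eigenvalue by summing geometric series. The other two follow from the resolvent expansion of each of the $O(\log N)$ terms of $\Lambda$, using (4.1). ∎

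We call $H$ *regular* if $\max_a\operatorname{tr}\Pi_a\Lambda\le N^\varepsilon$. By Lemma 4.1, this maximum is $O(\log N)$ with overwhelming probability. We write $x\lesssim y$ if $|x|\le N^{C\varepsilon}y$ for large $N$, with $C$ an absolute constant. If $H$ is regular and $A$ is supported on boundedly many sites, then $\|A\|_\Lambda\lesssim\|A\|$.

## 5 Removal of time evolution

Let $\mathfrak E$ be the set of all ensembles $M$ with the given structure and moment bounds. We enlarge the constants $C_q$ so that $\mathfrak E$ contains all ensembles used below. Write $H=N^{-1/2}\sum_eA_e(y_e)$, where $e$ runs over the independent entries and $A_e$ is real linear and supported on the one or two sites of $e$. Let $\partial_e$ denote a derivative in a direction $A_e(y)$ with $|y|\le1$.

A *control function* is a nondecreasing function $b(\Lambda)$ with $N^{-2}\le b\le N^C$ and $b(2\Lambda)\le2b(\Lambda)$. We put $\|b\|=\sup_{\mathfrak E}\mathbb Eb$. We say that $b$ *controls* $\varphi(H)$ to order $q$ if all derivatives of $\varphi$ in entry directions, of orders $1$ to $q$, are $\lesssim b$ at regular $H$ and at most $N^C$ everywhere.

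**Lemma 5.1.** *Suppose two ensembles in $\mathfrak E$ differ only in the law of the entry $e$, and $b$ controls $\varphi$ to order $q\le6$. Let $H^0$ be $H$ with this entry set to zero, and let $\Delta_j$ be the difference of its $j$-th moment tensors. Then*

$$\mathbb E\varphi-\mathbb E'\varphi-\sum_{1\le j<q}\frac{N^{-j/2}}{j!}\big\langle\Delta_j,\mathbb E\,\partial_e^j\varphi(H^0)\big\rangle\lesssim N^{-q/2}\|b\|.$$

*For $1\le j<q$, also $\mathbb E\,\partial_e^j\varphi(H^0)\lesssim\|b\|$ and $\mathbb E\,\partial_e^j\varphi(H^0)-\mathbb E\,\partial_e^j\varphi(H)\lesssim N^{-1/2}\|b\|$.*

**Proof.** Apply Taylor's formula at $H^0$. With overwhelming probability, both versions of the entry have modulus at most $N^\varepsilon$. Then Lemma 4.3(3) shows that every intermediate matrix is regular and has weight at most $2\Lambda(H)$. The complementary event is negligible by the polynomial bounds. ∎

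**Proof of Theorem 2.4.** For $s>0$ let $\Theta_s=\sum_i(s^2+(Nd_i)^2)^{-1}$. This is a constant multiple of $N^{-1}\operatorname{Im}\operatorname{tr}G(is/N)$. At the spectral parameter $is/N$, Lemma 4.3(1) gives $[G]+[N^{-1}G^2]\le C_sN^\varepsilon$. By (4.1), any smooth function of finitely many $\Theta_s$ with bounded derivatives is controlled by $b=1$ to order five.

We replace the entries of $Y$, one at a time, by those of $Y_t/\sqrt{1+t}$, where $t\le2T$. Off the diagonal, two moments agree and the third and fourth differ by $O(t)$. On the diagonal, the means agree and the second moments differ by $O(t)$. By Lemma 5.1, the total change in expectation is

$$\lesssim N^2(tN^{-3/2}+N^{-5/2})+N(tN^{-1}+N^{-3/2})\le CN^{-1/6}.$$

By Theorem 3.1, the variables $\Theta_s$ therefore converge jointly in law to $\sum_i(s^2+x_i^2)^{-1}$.

These variables determine the finite measure $\sum_i(1+(Nd_i)^2)^{-1}\delta_{Nd_i}$ on $[0,\infty]$, whose mass is $\Theta_1$. So this measure converges in law to $\sum_i(1+x_i^2)^{-1}\delta_{x_i}$. The limit has no mass at $0$ or $\infty$. Hence each $Nd_i$ converges and the tails $\sum_{i>k}(Nd_i)^{-2}$ are uniformly small, which is the claim. ∎

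## 6 Random rotations

Fix finitely many pairs $(\eta,\mu)$, where $\eta\in\{\eta_0,2\eta_0\}$ and $\mu$ is a compactly supported probability measure. Let $\mathcal L(H,W)$ be the vector of the corresponding quantities $\log\int F_\eta\,\mathrm d\mu$. The group acts on $W$ by $\gamma\cdot W=U_\gamma WV_\gamma^*$, and $\mathcal L$ is invariant under the simultaneous action on $M$ and $W$.

**Proposition 6.1.** *Let $\psi$ be smooth and bounded, with bounded derivatives. If $\gamma$ is Haar distributed on $\mathcal K$ and independent of $M$, then*

$$\mathbb E\psi(\mathcal L(H,J))-\mathbb E\psi(\mathcal L(H,\gamma\cdot J))\to0.$$

We will show that a regularized version of this expectation is almost harmonic as a function of $\gamma$.

### 6.1 Haar matrices

Let $\mathcal K_0\subset\mathcal K$ be the corresponding product of the groups $SO(N)$, $SU(N)$ and $Sp(N)$. Suppose $\gamma_0$ is Haar on $\mathcal K_0$, and $\gamma_1$ is independent and Haar on the subgroup acting on site $1$. Then $\gamma_0\gamma_1$ and $\gamma_1\gamma_0$ are Haar on $\mathcal K$.

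In the Hilbert–Schmidt metric, $\mathcal K_0$ has Ricci curvature at least $cN$ and diameter $O(\sqrt N)$ [AGZ, Section 4.4 and Appendix F]. By Bakry–Émery theory [BGL], a $1$-Lipschitz function on $\mathcal K_0$ is subgaussian with variance $O(1/N)$, and the heat semigroup satisfies

$$\|\nabla P_sh\|_\infty\le e^{-cNs}\|\nabla h\|_\infty.\tag{6.1}$$

**Lemma 6.2.** *Let $g_N=\sqrt N\,U_\gamma^*JV_\gamma$ with $\gamma$ Haar on $\mathcal K$. For every matrix $A$,*

$$\mathbb E\exp(\operatorname{Re}\operatorname{tr}Ag_N)\le\exp(C\|A\|_2^2).\tag{6.2}$$

*Every finite corner of $g_N$ converges in law to a centered Gaussian matrix.*

**Proof.** For $N\ge4$, the first two moments of Haar measure on $\mathcal K$ and on $\mathcal K_0$ agree. They also agree with those of Gaussian matrices over the same fields, divided by $\sqrt N$. So (2.2) holds for $\mathcal K_0$ and for these Gaussian matrices.

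Write $\gamma=\gamma_0\gamma_1$ and condition on $\gamma_1$. Then $\operatorname{Re}\operatorname{tr}Ag_N$ is a centered $C\sqrt N\|A\|_2$-Lipschitz function of $\gamma_0$, which gives (6.2).

The first $q$ columns of each factor of $\gamma$ have the law of $\Gamma(\Gamma^*\Gamma)^{-1/2}$, where $\Gamma$ is an $N\times q$ Gaussian matrix and $\Gamma^*\Gamma/N\to I$. Recall that $J$ is a direct sum of $N/2$ identical blocks. Up to left and right factors tending to the identity, a corner of $g_N$ is therefore $N^{-1/2}$ times a sum of $N/2$ i.i.d. centered matrices. The central limit theorem applies. ∎

### 6.2 A smooth observable

The shift $N^{-1/2}\widehat{\zeta W}$ is much larger than $\eta_0$ and may break the symmetry of $H$. We control it with the functional

$$Q(H,W)=N^{-2}\operatorname{tr}(\Lambda\widehat W)^4=\big\|N^{-1/2}\Lambda^{1/2}\widehat W\Lambda^{1/2}\big\|_4^4.$$

**Lemma 6.3.** *For Haar distributed $\gamma$, we have $Q(H,\gamma\cdot J)\le N^{-2\varepsilon/3}$ with overwhelming probability.*

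**Proof.** Condition on $M$ and bring it to normal form. Then $\Lambda$ is diagonal and $W$ has the law of $N^{-1/2}g_N$. By Corollary 4.2 and Lemma 4.3(1), the indices split into $O(\log N)$ groups, labelled by dyadic $\eta\in[\eta_1,2]$. The group $\eta$ has size $O(N\eta)$, and $\Lambda\le C/\eta$ on it.

For $\eta\le\eta'$, (6.2) and a net argument bound the norm of the $(\eta,\eta')$ block of $\widehat W$ by $C\sqrt{\eta'}$, with overwhelming probability. This block has rank $O(N\eta)$. Its contribution to $Q^{1/4}$ is therefore at most

$$CN^{-1/2}(N\eta)^{1/4}\sqrt{\eta'}\,(\eta\eta')^{-1/2}=C(N\eta)^{-1/4}\le CN^{-\varepsilon/4}.$$

Sum over the $O(\log^2N)$ blocks. ∎

Take a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Define

$$\Phi(H,W)=\chi(N^{\varepsilon/2}Q)\,\psi(\mathcal L).$$

**Lemma 6.4.** *For all $H$ and $W$, directions $A_j$ in $H$ and $B_j$ in $W$, and $1\le q+l\le8$,*

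$$\partial_{A_1}\cdots\partial_{A_q}\partial_{B_1}\cdots\partial_{B_l}\Phi\lesssim\prod_{j\le q}\|A_j\|_\Lambda\prod_{j\le l}N^{-1/2}\|\widehat B_j\|_\Lambda.$$

**Proof.** We may assume $Q\le N^{-\varepsilon/2}$. The derivatives of $N^{\varepsilon/2}Q$ obey the bound by Lemma 4.3(2) and Hölder's inequality.

Let $E=N^{-1/2}\widehat{\zeta W}$ with $\zeta$ bounded. Since $\Lambda$ is an even function of $H$, it is block diagonal, so $\|\Lambda^{1/2}E\Lambda^{1/2}\|\le|\zeta|Q^{1/4}=o(1)$. The Neumann series gives $[G_1]\le C$ for $G_1=(H-E-i\eta_1)^{-1}$. For $G_0=(H-E-i\eta)^{-1}$ with $\eta\in\{\eta_0,2\eta_0\}$, the resolvent identity gives

$$G_0=G_1+zG_1^2+z^2G_1G_0G_1,\qquad z=i(\eta-\eta_1).$$

Using $\|\Lambda\|\le C/\eta_1$ and $\|G_0\|\le1/\eta_0$, we obtain $[G_0]\le CN^{2\varepsilon}$.

The derivatives of $L_\eta(\zeta)$ are sums of traces of alternating products of $G_0$ and the directions. They obey the bound by (4.1). Finally, the derivatives of $\log\int F_\eta\,\mathrm d\mu$ are polynomials in averages of products of derivatives of $\log F_\eta$, taken under the probability measure proportional to $F_\eta\mu$. ∎

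### 6.3 Gaussian rows

For a set $I$ of at most four sites, let $\mathbb E_I$ be the expectation when all entries touching $I$ are replaced by those of the Gaussian blocks. This law is invariant under the subgroup of $\mathcal K$ acting on $I$. Let $S_c=1-2\Pi_c$, and write $\varphi^c(H)=\varphi(S_cHS_c)$.

**Lemma 6.5.** *Suppose $b$ controls $\varphi$ to order six and, for each site $c\notin I$, $b_c$ controls $\varphi^c-\varphi$ to order three. Then*

$$\mathbb E\varphi-\mathbb E_I\varphi\lesssim N^{-1}\|b\|+N^{-3/2}\sum_{c\notin I}\|b_c\|.$$

**Proof.** Replace the entries touching $I$ one at a time. There are $O(1)$ entries inside $I$, and each costs $\lesssim N^{-1}\|b\|$. By Lemma 5.1, an entry $e$ joining $I$ to a site $c\notin I$ costs

$$\lesssim N^{-3/2}|\mathbb E\,\partial_e^3\varphi|+N^{-2}\|b\|,$$

where the expectation is taken in an ensemble of $\mathfrak E$.

To estimate this expectation, make all entries touching $c$ Gaussian. By Lemma 5.1 applied to $\partial_e^3\varphi$, this changes it by $\lesssim N^{-1/2}\|b\|$. The new law is invariant under conjugation by $S_c$, and $S_cA_eS_c=-A_e$. Under this law $\mathbb E\,\partial_e^3\varphi^c=-\mathbb E\,\partial_e^3\varphi$, so

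$$2\,\mathbb E\,\partial_e^3\varphi=\mathbb E\,\partial_e^3(\varphi-\varphi^c)\lesssim\|b_c\|.$$

Summing over the $O(N)$ entries proves the lemma. ∎

**Corollary 6.6.** *Uniformly over $\mathfrak E$, we have $\|\mathbb E\Lambda\|\lesssim1$.*

**Proof.** Let $\varphi$ be a matrix element of $\Pi_a\Lambda\Pi_{a'}$ with $a\ne a'$, and take $I=\{a,a'\}$. Then $\varphi^c=\varphi$ for $c\notin I$, and $\mathbb E_I\varphi=0$ by invariance under $S_a$. By Lemma 4.3(2), $b=1$ controls $\varphi$. Lemma 6.5 gives $\mathbb E\varphi\lesssim N^{-1}$. The diagonal blocks of $\mathbb E\Lambda$ are $\lesssim1$, so all absolute row sums are $\lesssim1$. ∎

### 6.4 Conclusion

Put $h(\gamma)=\mathbb E\Phi(H,\gamma\cdot J)$. For $\mathfrak a$ in the Lie algebra of $\mathcal K$, let $D_{\mathfrak a}$ be the derivative along $\gamma\mapsto e^{s\mathfrak a}\gamma$.

**Lemma 6.7.** *If $\mathfrak a,\mathfrak a'$ have bounded norm and are supported on a set $I$ of at most four sites, then $D_{\mathfrak a}D_{\mathfrak a'}h\lesssim N^{-3/2}$, uniformly on $\mathcal K$.*

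**Proof.** Fix the unitary matrix $W=\gamma\cdot J$, and let $\varphi(H;W)$ be the corresponding second derivative of $\Phi$. Under $\mathbb E_I$, the expectation of $\Phi$ does not change when $W$ is rotated on $I$. Hence $\mathbb E_I\varphi=0$, and it suffices to apply Lemma 6.5.

The element $\mathfrak a$ acts on $\widehat W$ by commutator with a bounded matrix supported on $I$. So $\varphi$ is the sum of a first and a second $W$-derivative of $\Phi$, in directions that are single or double commutators of this kind. Put $\Pi_I=\sum_{a\in I}\Pi_a$ and

$$m_I=N^{-1}\operatorname{tr}\Pi_I\big(\Lambda+\widehat W\Lambda\widehat W\big).$$

Then $N^{-1}\le m_I\le1$, and $\|m_I\|\lesssim N^{-1}$ by Corollary 6.6. By Cauchy–Schwarz, at regular $H$ each direction $B$ satisfies $N^{-1/2}\|\widehat B\|_\Lambda\lesssim m_I^{1/2}$. Thus Lemma 6.4 shows that $b=m_I^{1/2}$ controls $\varphi$, and $\|b\|\lesssim N^{-1/2}$.

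Now let $c\notin I$. Conjugation by $S_c$ is the action of an element of $\mathcal K$ that commutes with $\mathfrak a$ and $\mathfrak a'$. By invariance, $\varphi^c$ is therefore obtained from $\varphi$ by replacing $\widehat W$ with $\widehat W+\Delta$, where

$$\Delta=-2\Pi_c\widehat W-2\widehat W\Pi_c+4\Pi_c\widehat W\Pi_c.$$

As before, $N^{-1/2}\|\Delta\|_\Lambda\lesssim m_{\{c\}}^{1/2}$. The single and double commutators of $\Delta$ are supported on $I\cup\{c\}$. They have norm $O(w_c)$, where $w_c=\|\Pi_I\widehat W\Pi_c\|$.

Differentiate $\varphi$ along the segment from $\widehat W$ to $\widehat W+\Delta$. The derivative either adds the direction $\Delta$ or replaces one direction by a commutator of $\Delta$. Lemma 6.4 holds along the whole segment, so $\varphi^c-\varphi$ is controlled by

$$b_c=m_I^{1/2}m_{\{c\}}^{1/2}+N^{-1/2}w_c.$$

Since $\sum_cw_c^2=O(1)$, we have $\sum_c\|b_c\|\lesssim1$. Lemma 6.5 gives the result. ∎

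**Proof of Proposition 6.1.** The Lie algebra of $\mathcal K$ has an orthonormal basis of $O(N^2)$ elements, each supported on at most two sites. The Laplacian $\Delta_0$ of $\mathcal K_0$ is the sum of their squares, minus one term $D_{\mathfrak z}^2$ for each unitary factor. Here $\mathfrak z=N^{-1/2}\sum_aiE_{aa}$ spans the center of that factor. Expanding these terms and applying Lemma 6.7 gives $\Delta_0h\lesssim N^{1/2}$.

Lemma 6.4 also gives $\|\nabla h\|_\infty\le N^C$. Take $s=N^{-1}\log^2N$. By (6.1),

$$\Big|h(\mathrm{id})-\int_{\mathcal K_0}h\Big|\le s\|\Delta_0h\|_\infty+C\sqrt N\,e^{-cNs}\|\nabla h\|_\infty\lesssim N^{-1/2}.$$

If $\gamma_1$ acts only on site $1$, it changes $\widehat W$ by a matrix $\Delta$ with $N^{-1/2}\|\Delta\|_\Lambda\lesssim m_{\{1\}}^{1/2}$ at regular $H$. Lemma 6.4 and Corollary 6.6 give $h(\gamma_1\gamma)-h(\gamma)\lesssim N^{-1/2}$. Therefore

$$h(\mathrm{id})-\int_{\mathcal K}h\lesssim N^{-1/2}.$$

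Apply this first with $\psi=1$. By Lemma 6.3, the cutoff $\chi(N^{\varepsilon/2}Q)$ has expectation $1-o(1)$ both for $W=\gamma\cdot J$ and for $W=J$. We may thus remove the cutoff on both sides for general $\psi$. ∎

## 7 The rotated model

**Proposition 7.1.** *The polynomials $f^{[k]}$ converge locally uniformly, in probability, to an entire function $f$ with $f(0)=1$. Let $W=\gamma\cdot J$ with $\gamma$ Haar distributed and independent of $M$. Then $\int F_\eta\,\mathrm d\mu$ converges in law to $\int|f|^2\,\mathrm d\mu$, jointly for $\eta\in\{\eta_0,2\eta_0\}$ and finitely many compactly supported probability measures $\mu$.*

The series $\sum x_p^{-1}$ cannot be expected to converge, so the determinant needs cancellation. It is supplied by the reflections (2.1).

**Lemma 7.2.** *Let $g$ be a finite random matrix satisfying (6.2). Partition its indices into groups $p$ of size at most $m_0$, and let $a_p,a_p'$ be matrices of norm at most $1$ supported on group $p$. Suppose that the law of the polynomial*

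$$\mathcal P(y,y')=\det\Big(I-\sum_p(y_pa_p+y_p'a_p')\,g\Big)$$

*is invariant under each substitution $y_p\mapsto-y_p$. For $y,y'\ge0$ put $u=(y_p^2,y_p')_p$. If $\mathcal P_0$ and $u_0$ are obtained by setting some of the variables to zero, then*

$$\mathbb E|\mathcal P-\mathcal P_0|^2\le\Xi(u)-\Xi(u_0),\qquad\Xi(u)=\int_0^\infty e^{-s}\prod_j(1+bsu_j)^{2m_0}\,\mathrm ds.$$

*The constant $b$ depends only on $m_0$ and the constant in (6.2). The function $\Xi$ is finite and continuous on the nonnegative cone of $\ell^1$.*

**Proof.** Expand $\mathcal P$ in principal minors, and each minor by linearity in its rows. Every variable has degree at most $m_0$. The coefficient of a monomial of degree $q$ is a signed sum of at most $C^q$ determinants of $q\times q$ matrices $\xi$. Each $\xi$ is a bounded linear image of $g$, so it also satisfies (6.2).

Integrating (6.2) against a Gaussian matrix $A$ gives $\mathbb Ee^{c\|\xi\|_2^2}\le C^{q^2}$. Hence $\mathbb E\|\xi\|_2^{2q}\le(Cq^2)^q$. Hadamard's inequality gives $|\det\xi|^2\le(\|\xi\|_2^2/q)^q$. So the coefficient has $L^2$ norm at most $C^q\sqrt{q!}$.

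Now expand $\mathbb E|\mathcal P-\mathcal P_0|^2$. By sign invariance, a pair of monomials contributes only if their product is even in every $y_p$. The product then equals $u^\kappa$ for a multi-index $\kappa$ with entries at most $2m_0$, and it involves a variable that was set to zero. Each $\kappa$ arises from at most $3^{|\kappa|}$ pairs. Their degrees satisfy $q+q'\le2|\kappa|$, so $\sqrt{q!\,q'!}\le2^{|\kappa|}|\kappa|!$.

The second moment is therefore at most $\sum_\kappa b^{|\kappa|}|\kappa|!\,u^\kappa$, summed over these $\kappa$. Writing $|\kappa|!=\int e^{-s}s^{|\kappa|}\,\mathrm ds$ gives the bound.

In a small $\ell^1$ neighborhood of a given $u$, we have $2m_0b\sum u_j\le1/2$ once a fixed finite set of $j$ is omitted. There the integrand is at most $C(1+s)^Ce^{-s/2}$. Dominated convergence gives the last claim. ∎

**Proof of Proposition 7.1.** The law of $g_N$ is invariant under the action of $\mathcal K$, in particular under the elements in (2.1). These elements change the sign of one $e_p$ and fix the others. The corners of $g$ inherit this invariance, as well as (6.2).

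Condition on $x$ and apply Lemma 7.2 to $\zeta g$, with $a_p=e_p^*$, $y_p=x_p^{-1}$ and $y'=0$. Let $u=(x_p^{-2})\in\ell^1$, and let $u^{[k]}$ be its truncation to $i\le k$. For $k'>k$, uniformly for bounded $\zeta$,

$$\mathbb E\big[|f^{[k']}(\zeta)-f^{[k]}(\zeta)|^2\,\big|\,x\big]\le\Xi(u)-\Xi(u^{[k]}).$$

The right side tends to zero as $k\to\infty$. Cauchy's formula gives locally uniform convergence, and this defines $f$.

For the second claim, bring $M$ to normal form. Then $W$ may be replaced by $N^{-1/2}g_N$, independent of the singular values. With $x_{N,p}=Nd_p$ and $\tau=N\eta$,

$$F_\eta(\zeta)=\det\Big(I-\sum_p\big(y_p\widehat{e_p}+iy_p'\widehat{e_p}^{\,2}\big)\widehat{\zeta g_N}\Big),\qquad y_p=\frac{x_{N,p}}{x_{N,p}^2+\tau^2},\quad y_p'=\frac\tau{x_{N,p}^2+\tau^2}.$$

By Theorem 2.4, independence of the blocks, and Skorokhod's theorem, we may assume that $(x_{N,p}^{-1})\to(x_p^{-1})$ in $\ell^2$ almost surely. Since $\tau\to0$, the sequence $(y_p^2,y_p')$ converges to $(u,0)$ in $\ell^1$.

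Let $F^{[k]}_\eta$ be obtained by setting all $y_p'$, and all $y_p$ with $i>k$, to zero. Lemma 7.2 gives, for every $\rho$,

$$\limsup_{N\to\infty}\ \sup_{|\zeta|\le\rho}\mathbb E\big[|F_\eta(\zeta)-F_\eta^{[k]}(\zeta)|^2\,\big|\,x_N\big]\le\Xi(u)-\Xi(u^{[k]}).$$

On the other hand,

$$F_\eta^{[k]}(\zeta)=\Big|\det\Big(I-\zeta\sum_{i\le k}y_pe_p^*g_N\Big)\Big|^2.$$

By Lemma 6.2 this converges in law to $|f^{[k]}|^2$, locally uniformly and jointly for the two values of $\eta$. Letting $k\to\infty$ completes the proof. ∎

## Appendix A. The symmetry classes

Let $\sigma=\operatorname{diag}(1,-1)\otimes I$ and $\omega=\omega_0\otimes I$. The following 28 ensembles have the form in Definition 2.2.

1. $X=Y$, with $Y$ an unconstrained real, complex or quaternion block (3 classes).
2. $X=Y$ and $X=\omega Y$, with $Y$ complex symmetric or complex antisymmetric (4 classes).
3. $X=\sigma Y$ and $X=\omega Y$, with $Y$ real antisymmetric; $X=\sigma Y$ and $X=\mathbf iY$, with $Y$ quaternion anti-Hermitian (4 classes).
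4. $X=\left(\begin{smallmatrix}0&Y\\Y'&0\end{smallmatrix}\right)$, with $Y,Y'$ independent blocks of the same type (7 classes).
5. $X=\left(\begin{smallmatrix}0&Y\\Y^\flat&0\end{smallmatrix}\right)$, with $Y^\flat$ as follows (10 classes):
   - $Y^T$, $\omega Y^T\omega$, $\overline Y$ or $\sigma Y^*\sigma$, for unconstrained complex $Y$;
   - $\sigma Y^*\sigma$ or $\omega Y^*\omega$, for unconstrained real $Y$;
   - $\sigma Y^*\sigma$ or $\mathbf iY^*\mathbf i$, for unconstrained quaternion $Y$;
   - $\sigma\overline Y\sigma$, for complex symmetric or antisymmetric $Y$.

In each case, every nonzero block of $U_\gamma^*JV_\gamma$ has the form $U_1^*jU_2$. Here $\pm j\in\{1,\sigma,\omega,\mathbf i\}$, and $U_1,U_2$ are factors of $\gamma$ or their conjugates. One of three alternatives holds:

- $U_1$ and $U_2$ come from independent factors;
- $U_2=\overline{U_1}$ is Haar on $U(N)$;
- $U_1=U_2$ and $j$ has trace zero as a complex matrix.

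The mean vanishes in all three, the second by invariance under phases. So (2.2) holds.

The ten complex vector spaces in the list are the complex ensemble in item 1, the four in item 2, the three complex ones in item 4, and the first two in item 5. In the classification of [KSUS], our list consists of the classes whose point-gap classifying space has no factor $\mathcal C_0$, $\mathcal R_0$ or $\mathcal R_4$. This identification is not used in the proofs. The remaining ten classes are built from Hermitian blocks, for which (2.1) fails.
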